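\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\QQb}{\overline{\mathbb Q}}
\newcommand{\KKb}{\overline{\mathbb K}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Finiteness of arithmetic degrees holds for surfaces and fails for threefolds}
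\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kawaguchi and Silverman conjectured that a dominant rational self-map of a smooth projective variety over $\QQb$ has an arithmetic degree at every point with well-defined orbit, and that these degrees form a finite set. Lesieutre and Satriano disproved finiteness on $\PP^4$. We determine the dimensions in which it holds. For every dominant rational self-map of a surface, we prove that arithmetic degrees exist and take finitely many values. On $\PP^3$, we give a quadratic birational map over $\QQ$ which has infinitely many arithmetic degrees at $\QQ$-points.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over $\QQb$ and $f\colon X\rat X$ a dominant rational map, with dynamical degrees $\lambda_i(f)$. Write $X_f(\QQb)$ for the set of points none of whose iterates is a point of indeterminacy. Following Silverman \cite{Sil}, the \emph{arithmetic degree} of $P\in X_f(\QQb)$ is
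\[
\alpha_f(P)=\lim_{n\to\infty}\max\bigl(h_H(f^n(P)),1\bigr)^{1/n}
\]
whenever this limit exists. Here $h_H$ is a Weil height for an ample divisor $H$, and the choice of $H$ does not matter. This paper concerns the following part of a conjecture of Kawaguchi and Silverman, who proved it for morphisms \cite{KS2}.

\begin{conjecture}[{\cite[Conjecture 6ac]{KS1}}]\label{conj:KS}
The limit $\alpha_f(P)$ exists for all $P\in X_f(\QQb)$, and it takes only finitely many values.
\end{conjecture}

Lesieutre and Satriano \cite{LS} found a birational map of $\PP^4$ with infinitely many arithmetic degrees. They suggested that finiteness might be restored by considering only points of bounded degree over $\QQ$. Our first result lowers the dimension and rules out this correction.

\begin{theorem}\label{thm:three}
Let $f\colon\PP^3\rat\PP^3$ be the birational map
\[
[X;Y;T;W]\mapsto[XY;\ XY+(Y+W)(Y-T);\ T(Y-T);\ W(Y-T)].
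\]
For each integer $m\geq2$, the point $P_m=[1;m+1;m;1]$ has a well-defined orbit, and $\alpha_f(P_m)$ is the positive root of $x^m=x^{m-1}+\dots+x+1$. These roots increase strictly to $2$.
\end{theorem}

Our main result is that the dimension cannot be lowered again.

\begin{theorem}\label{thm:two}
Conjecture \ref{conj:KS} holds for every dominant rational self-map $f$ of a smooth projective surface over $\QQb$. More precisely, $\alpha_f(P)$ exists for all $P\in X_f(\QQb)$, and
\[
\alpha_f(P)\in\{1,\ \lambda_2(f)/\lambda_1(f),\ \lambda_1(f)\}
\]
unless the orbit of $P$ enters one of finitely many periodic cycles of curves. Each of these cycles contributes at most one further value.
\end{theorem}

A rational self-map of a smooth curve is a morphism, and the map of Theorem \ref{thm:three} can be multiplied by an identity map. So Conjecture \ref{conj:KS} holds in dimension $N$ if and only if $N\leq2$, and the same is true of its restriction to points of bounded degree. The further prediction in \cite{KS1} that arithmetic degrees are algebraic integers already fails on $\PP^2$, by Matsuzawa and Wang \cite{MW}.

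The closest earlier results concern Zariski dense orbits. For surfaces, Xie \cite{Xie} proved that such an orbit has $\alpha_f(P)=\lambda_1(f)$ if $\lambda_2(f)<\lambda_1(f)$ or $\lambda_2(f)=\lambda_1(f)^2$; the second case is due to Matsuzawa and Wang \cite{MW}. In any dimension, Matsuzawa \cite{Mat} proved that $\alpha_f(P)$ exists and is one of the ratios $\lambda_i(f)/\lambda_{i-1}(f)$, provided the orbit meets every proper closed subset finitely often. We remove that proviso for surfaces.

The main difficulty in Theorem \ref{thm:two}, however, comes from orbits that are not dense. A non-invertible map can have infinitely many periodic curves. If $C$ is a curve of period $N$, then the infinite orbits on $C$ have arithmetic degree
\[
d(C)=\deg(f^N|_C)^{1/N},
\]
and this number can drop when the cycle of $C$ passes through indeterminacy points. We show that only finitely many cycles behave exceptionally.

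\begin{theorem}\label{thm:curves}
Let $f$ be as in Theorem \ref{thm:two}. For all but finitely many periodic curves $C$, the number $d(C)$ equals $1$, $\lambda_2(f)/\lambda_1(f)$ or $\lambda_1(f)$.
\end{theorem}

Theorem \ref{thm:three} follows the strategy of \cite{LS}, which is to take the total space of a family of surface maps with infinitely many dynamical degrees. We use a one-parameter family which, up to a change of coordinates, is due to Xie and appears in work of Silverman and Call \cite[\S4]{SC}.

For the other two theorems we use the eigenclasses $\theta^*$ and $\theta_*$ of Boucksom, Favre and Jonsson \cite{BFJ}. An infinite sequence of exceptional cycles would accumulate on one of them. If that class has self-intersection zero, we show that each curve passes through only finitely many of its base points, and an energy argument then computes $d(C)$. This step adapts Bogomolov's symmetric differentials \cite{Bog}, applied to a limit class in the spirit of McQuillan \cite{McQ}, and the counting of inverse branches of Briend and Duval \cite{BD}. If the class has positive self-intersection, we compute $d(C)$ from the Galois action on the tower of fields defined by the iterates of $f$. The index which appears there is modelled on Willis's scale \cite{Wil} and on its use for difference fields by Chatzidakis and Hrushovski \cite{CH}.

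\section{Proof of Theorem \ref{thm:three}}

\begin{proof}[Proof of Theorem \ref{thm:three}]
In the chart $W=1$, the map is
\[
(x,y,t)\mapsto(x',\,y+1+x',\,t),\qquad x'=\frac{xy}{y-t},
\]
which is clearly birational. Let $f_m$ be its restriction to the plane $t=m$.

We first compute $\lambda_1(f_m)$. The indeterminacy points of $f_m$ are $(0,m)$ and $[1;0;0]$. It contracts only the lines $y=0$ and $y=m$, to $(0,1)$ and $[1;1;0]$ respectively. It acts on the line $x=0$ by $y\mapsto y+1$, and on the line at infinity by $[X;Y;0]\mapsto[X;X+Y;0]$. Blow up the points $(0,k)$ for $1\leq k\leq m$, with exceptional curves $E_k$. The lifted map sends the line $y=0$ onto $E_1$, sends $E_k$ onto $E_{k+1}$ for $k<m$, and sends $E_m$ onto the line $y=x+m+1$. So it contracts only the line $y=m$, whose orbit $[1;k;0]$, $k\geq1$, avoids the indeterminacy locus. Hence the lift is algebraically stable, and $\lambda_1(f_m)$ is its spectral radius on the Picard group \cite[\S1]{DF}. If $H$ is the class of a line, then
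\[
f_m^*H=2H-E_m,\qquad f_m^*E_1=H,\qquad f_m^*E_{k+1}=E_k\quad(1\leq k<m).
\]
The characteristic polynomial is $x^{m+1}-2x^m+1=(x-1)(x^m-x^{m-1}-\dots-1)$. Its root of largest modulus is the positive solution $\delta_m$ of $\sum_{k=1}^mx^{-k}=1$, and $\delta_m$ increases strictly to $2$.

Now let $(x_n,y_n)$ be the $f_m$-orbit of $(1,m+1)$. By induction, $x_n$ is positive and increasing, and $y_n\geq m+1+n$. In particular the $f$-orbit of $P_m$ is well-defined. We have
\[
x_n=\prod_{k<n}\Bigl(1+\frac m{y_k-m}\Bigr).
\]
If $x_n$ were bounded, then $y_n=O(n)$ and this product would diverge. So $x_n\to\infty$, which gives $y_n/n\to\infty$, which in turn gives $\log x_n=o(\log n)$. Thus $x_n\to\infty$ and $x_n=o(y_n^\varepsilon)$ for every $\varepsilon>0$. Every nonzero polynomial in $x,y$ therefore has one dominant monomial along the orbit, so the orbit is Zariski dense in the plane. Since $\lambda_2(f_m)=1<\delta_m$, the theorem of Xie \cite{Xie} quoted above gives $\alpha_f(P_m)=\alpha_{f_m}(1,m+1)=\delta_m$.
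\end{proof}

\section{Proof of Theorem \ref{thm:two}}

From now on $X$ is a surface and $H$ is very ample. We put
\[
\lambda=\lambda_1(f),\qquad e=\lambda_2(f),\qquad\mu=e/\lambda,
\]
so that $e$ is the topological degree. A \emph{model} is an iterated blow-up $Y\to X$. A \emph{prime divisor} is an irreducible curve on some model, identified with its valuation. It is either an irreducible curve of $X$, which we simply call a \emph{curve}, or it is \emph{exceptional}. Every prime divisor $E$ has an image $f(E)$, which is a prime divisor, and a degree $\deg(f|_E)\leq e$. A \emph{cycle} is a periodic orbit consisting of curves, and a \emph{periodic curve} is a member of a cycle.

We use the language of \cite{BFJ}. A \emph{Cartier class} is a real numerical class on some model, identified with its pullbacks. A \emph{Weil class} $\theta$ is a linear form on Cartier classes, or equivalently a family of classes $\theta_Y$ compatible under pushforward. It is \emph{nef} if every $\theta_Y$ is nef. The Cartier classes have a Hilbert space completion $L^2$, to which the intersection form extends. Here are the facts we need. As noted in the introduction of \cite{BFJ}, they hold over any algebraically closed field.

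\begin{proposition}[{\cite[\S\S1--3]{BFJ}}]\label{prop:BFJ}
\leavevmode
\begin{enumerate}
\item Nef classes lie in $L^2$, and the Hodge index theorem holds there. Two nonzero nef classes have positive product, unless they are proportional and of square zero.
\item The operators $f^*$ and $f_*$ on $L^2$ are continuous and adjoint. They preserve nef classes and Cartier classes, and $f_*f^*=e$.
\item We have $e\leq\lambda^2$, and $H\cdot f^{n*}H\geq c\lambda^n$ for some $c>0$.
\item If $e<\lambda^2$, there are nef classes $\theta^*,\theta_*$ with $f^*\theta^*=\lambda\theta^*$, $f_*\theta_*=\lambda\theta_*$, $(\theta^*)^2=0$ and $\theta^*\cdot\theta_*=1$. Uniformly for $\alpha$ in a bounded subset of $L^2$,
\[
f^{n*}\alpha=\lambda^n(\alpha\cdot\theta_*)\theta^*+O(e^{n/2}),\qquad
f^n_*\alpha=\lambda^n(\alpha\cdot\theta^*)\theta_*+O(e^{n/2}).
\]
\end{enumerate}
\end{proposition}

For a point $p$ on or infinitely near $X$, let $E_p$ be the total transform of the exceptional curve over $p$, and let $m_p(C)$ be the multiplicity at $p$ of the strict transform of $C$. A nef class can be written $\theta=\theta_X-\sum a_pE_p$ with $a_p=\theta\cdot E_p\geq0$ and $\sum a_p^2<\infty$. The numbers $a_p$ do not increase on passing to an infinitely near point. We call $p$ a \emph{base point} of $\theta$ if $a_p>0$, and we call $\theta$ \emph{summable} if $\sum a_p<\infty$. Since $K_Y=K_X+\sum E_p$, summed over the points blown up in $Y$, the class $\theta$ is summable exactly when the numbers $K_Y\cdot\theta$ are bounded above.

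If $\alpha$ is a Cartier class and $E$ a prime divisor, let $\langle\alpha,E\rangle$ be their intersection number on any model carrying both. For nef $\theta$, the numbers $\theta_Y\cdot E$ decrease with $Y$, and we let $\langle\theta,E\rangle\geq0$ be their infimum. We say that $E$ is \emph{$\theta$-null} if $\langle\theta,E\rangle=0$. For a curve $C$ we have $m_p(C)\leq H\cdot C$, and therefore
\begin{equation}\label{eq:tail}
0\leq\theta_Y\cdot C-\langle\theta,C\rangle=\sum a_pm_p(C)\leq(H\cdot C)\sum a_p,
\end{equation}
where the sums run over the points not blown up in $Y$. For any dominant map $\pi$ of surfaces,
\begin{equation}\label{eq:proj}
\langle\pi^*\theta,E\rangle=\deg(\pi|_E)\,\langle\theta,\pi(E)\rangle.
\end{equation}
For Cartier classes this is the projection formula. In general, given a model $Y'$ of the source, the nef classes $\pi^*\theta$ and $\pi^*\theta_Y$ agree on $Y'$ for all sufficiently high $Y$ \cite[\S2]{BFJ}, which gives ``$\geq$''. Given $Y$, choose $Y'$ on which $\pi$ is a morphism to $Y$. Then $\pi^*\theta_Y-(\pi^*\theta)_{Y'}$ is represented by an effective divisor contracted by $\pi$, which gives ``$\leq$''.

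The Cartier classes form a space of countable dimension, so pointwise convergence of linear forms on it is metrizable. For a nonzero nef class $\theta$, put $[\theta]=\theta/(\theta\cdot H)$, and let $\cN$ be the set of all these forms. It is compact and bounded in $L^2$, and its topology is the weak topology. For a curve $C$, let $[C]$ be the form $\alpha\mapsto\langle\alpha,C\rangle/(H\cdot C)$. A big class is nonnegative on all but finitely many curves. Hence every sequence of distinct curves has a subsequence converging to a point of $\cN$. By \eqref{eq:tail},
\begin{equation}\label{eq:cont}
\text{if $\theta$ is summable and $[C_i]\to\gamma\in\cN$, then }\ \langle\theta,C_i\rangle/(H\cdot C_i)\to\theta\cdot\gamma.
\end{equation}

For a linear form $\gamma$ with $\gamma(f^*H)>0$, define
\[
\ell(\gamma)=\log\gamma(f^*H),\qquad T\gamma=(\gamma\circ f^*)/\gamma(f^*H).
\]
These maps are continuous. We have $T[\theta]=[f_*\theta]$, and $T[C]=[f(C)]$ if $f(C)$ is a curve. The average of $\ell$ over a cycle containing $C$ is $\log d(C)$. When $e<\lambda^2$, both $[\theta^*]$ and $[\theta_*]$ are fixed by $T$, and $\ell$ takes the values $\log\mu$ and $\log\lambda$ there. Proposition \ref{prop:BFJ} then shows that
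\begin{equation}\label{eq:NS}
T^n\to[\theta_*]\ \text{ uniformly on compact subsets of }\ \cN\setminus\{[\theta^*]\}.
\end{equation}

\begin{lemma}\label{lem:bog}
Let $C_i$ be distinct curves of bounded geometric genus, and suppose that $[C_i]\to\theta$ with $\theta^2=0$. Then $\theta$ is summable.
\end{lemma}

\begin{proof}
If $H\cdot C_i$ is bounded along a subsequence, the $a_p$ have a common denominator, so only finitely many are nonzero. Assume then that $H\cdot C_i\to\infty$, and suppose that $K_Y\cdot\theta>0$ for some model $Y$. We will reach a contradiction.

Put $K=K_Y$ and $\Delta=c_2(Y)-K^2/4$. Choose $0<\varepsilon<K\cdot\theta/4$, then $M>0$ with $6\varepsilon M>\Delta$, and then a model $\pi\colon Y'\to Y$ with $M\theta_{Y'}^2<\varepsilon$. A small perturbation of $\varepsilon H+M\theta_{Y'}$ is an ample $\QQ$-divisor $A$ on $Y'$ with
\[
3A^2>\Delta,\qquad(A-K/2)\cdot\theta<0.
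\]
For divisible $m$, let $\mathcal E_m=\Sym^m(\pi^*\Omega_Y)\otimes\cO(mA-mK/2)$. Riemann--Roch gives $\chi(\mathcal E_m)=(3A^2-\Delta)m^3/6+O(m^2)$. By Serre duality, $h^2(\mathcal E_m)=h^0(\mathcal E_m(K_{Y'}-2mA))$, which is at most $h^0(\mathcal E_m)$ for large $m$. So some $\mathcal E_m$ has a nonzero section.

This section restricts on the normalization of $C_i$ to a section of a line bundle of degree $m(2g(C_i)-2+\langle A-K/2,C_i\rangle)$, which is negative for large $i$. The tangent lifts of the $C_i$ therefore lie in its zero locus in $\PP(\pi^*T_Y)$. Infinitely many of them lie on one irreducible surface dominating $Y$, and they are leaves of the tautological foliation of that surface. By Jouanolou's theorem \cite{Jou}, a foliation of a projective surface with infinitely many algebraic leaves has a rational first integral. So infinitely many $C_i$ have bounded degree, a contradiction.
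\end{proof}

\begin{proposition}\label{prop:dense}
If $P\in X_f(\QQb)$ has Zariski dense orbit, then $\alpha_f(P)$ exists and equals $\lambda$ or $\mu$.
\end{proposition}

\begin{proof}
By \cite{Xie} we may assume $e<\lambda^2$. Put $P_n=f^n(P)$ and take $h=h_H\geq1$. By Northcott's theorem $h(P_n)\to\infty$. For each $\alpha$ in a basis of the Cartier classes, choose a height $h_\alpha$ on a model carrying $\alpha$. Put $\gamma_n(\alpha)=h_\alpha(P_n)/h(P_n)$, or $0$ for the finitely many $n$ such that $P_n$ is blown up in that model. Extend $\gamma_n$ linearly. For each $\alpha$ the sequence $\gamma_n(\alpha)$ is bounded, and up to $o(1)$ it is independent of the choices. Let $\Omega$ be the compact set of limit points of $(\gamma_n)$.

Every subsequence of $(P_n)$ has a further subsequence which either meets each curve finitely often or lies on one curve $C$. In the first case its limit forms are nonnegative on big classes, so they lie in $\cN$. In the second case the limit is $[C]$. Here the divisors $f^k(C)$ are all curves, since the $P_n$ are distinct, and they are pairwise distinct, since the orbit is dense. Thus $T$ and $\ell$ are defined on $\Omega$. By functoriality of heights, if $\gamma_{n_i}\to\gamma$, then
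\[
\gamma_{n_i+1}\to T\gamma,\qquad\log\bigl(h(P_{n_i+1})/h(P_{n_i})\bigr)\to\ell(\gamma).
\]
It follows that every limit point of $\frac1n\log h(P_n)$ has the form $\int\ell\,d\nu$, where $\nu$ is a $T$-invariant probability measure on $\Omega$. Such a measure gives no mass to the countably many non-periodic points $[C]$. By \eqref{eq:NS} it is supported on $\{[\theta^*],[\theta_*]\}$. So it is enough to show that $\Omega$ does not contain both of these points.

Suppose it does, and let $U$ be a closed neighborhood of $[\theta^*]$ not containing $[\theta_*]$. The sequence $(\gamma_n)$ leaves $U$ infinitely often, and it also stays in $U$ for arbitrarily long stretches. A limit of the terms immediately preceding such stretches is a point $\gamma\in\Omega$, not interior to $U$, with $T^k\gamma\in U$ for all $k\geq1$. By \eqref{eq:NS}, $\gamma\notin\cN$, so $\gamma=[C]$ for a curve $C$. The limit points of $[f^k(C)]$ form a $T$-invariant subset of $\cN\cap U$, so $[f^k(C)]\to[\theta^*]$. This has two consequences. First, the curves $f^k(C)$ have bounded genus, so $\theta^*$ is summable by Lemma \ref{lem:bog}. Second, $\langle f^{k*}H,C\rangle^{1/k}\to\mu<\lambda$. By \eqref{eq:proj} we have $\lambda^k\langle\theta^*,C\rangle=O(\langle f^{k*}H,C\rangle)$, so $C$ is $\theta^*$-null.

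Now repeat the argument with $U=\{\gamma:\gamma(\theta^*_Y)\leq\varepsilon\}$, where $0<\varepsilon<1/(\theta_*\cdot H)$. This set does not contain $[\theta_*]$. Since $\theta^*$ is summable, \eqref{eq:tail} shows that for a high enough model $Y$ its interior contains $[\theta^*]$ and every $\theta^*$-null curve. This contradicts the existence of $C$.
\end{proof}

We can now deduce Theorem \ref{thm:two} from Theorem \ref{thm:curves}, which is proved in the next section.

\begin{proof}[Proof of Theorem \ref{thm:two}]
A finite orbit has arithmetic degree $1$, and dense orbits are covered by Proposition \ref{prop:dense}. In the remaining case the orbit closure has dimension one. Each curve in it contains infinitely many points of the orbit, so $f$ maps it onto another such curve. Hence the orbit enters a cycle and stays there. If $C$ belongs to this cycle and has period $N$, then $f^N$ induces an endomorphism of degree $d(C)^N$ of the normalization of $C$. Along an infinite orbit of this endomorphism, heights grow like $d(C)^{Nk}$ if $d(C)>1$, and at most polynomially otherwise. Applying this to each curve of the cycle gives $\alpha_f(P)=d(C)$. Theorem \ref{thm:curves} completes the proof.
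\end{proof}

\section{Proof of Theorem \ref{thm:curves}}

Since $1\leq d(C)\leq e\leq\lambda^2$, we may assume $\lambda>1$. Fix a finite union of curves $Z$ such that $f$ restricts to a finite \'etale map from an open subset of $X$ onto $X\setminus Z$. Let $\cR$ be the set of prime divisors $f^n(Z_0)$, where $n\geq0$ and $Z_0$ is a component of $Z$. We call a curve \emph{ordinary} if it is not in $\cR$. If $f(E)$ is an ordinary curve, then so is $E$, and $f$ is unramified along $E$. All but finitely many cycles consist of ordinary curves.

\begin{lemma}\label{lem:lower}
There is a nonzero summable nef class $\theta_*$ with $f_*\theta_*=\lambda\theta_*$. If $e<\lambda^2$, it is a multiple of the class so named in Proposition \ref{prop:BFJ}. If $e=\lambda^2$ or $\theta_*^2=0$, then $f^*\theta_*=\mu\theta_*$.
\end{lemma}

\begin{proof}
For any model $Y$, resolve $f^n\colon X\rat Y$ and intersect the ramification formula with $H$. This gives $K_Y\cdot f^n_*H\leq K_X\cdot H$. For $t>\lambda$, put $S_t=\sum_{n\geq0}t^{-n}f^n_*H$. As $t$ decreases to $\lambda$, we have $S_t\cdot H\to\infty$, while $K_Y\cdot S_t$ stays bounded above. Since $f_*S_t=t(S_t-H)$, any limit point $\theta_*$ of $[S_t]$ satisfies $f_*\theta_*=\lambda\theta_*$ and $K_Y\cdot\theta_*\leq0$ for all $Y$. The second assertion follows from Proposition \ref{prop:BFJ}(4).

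Finally, $(f^*\theta_*)^2=e\theta_*^2$ and $f^*\theta_*\cdot\theta_*=\lambda\theta_*^2$. Under either hypothesis, the Hodge index theorem makes $f^*\theta_*$ proportional to $\theta_*$. The factor is $\mu$ because $f_*f^*=e$.
\end{proof}

When $e=\lambda^2$, we put $\theta^*=\theta_*$. The next two propositions deal with eigenclasses of $f^*$.

\begin{proposition}\label{prop:finite}
Assume $e\geq\lambda$. Let $(\theta,\kappa)$ be $(\theta^*,\lambda)$ or $(\theta_*,\mu)$, and suppose that $\theta$ is summable and $f^*\theta=\kappa\theta$. Then an ordinary periodic curve $C$ with $d(C)>1$ passes through only finitely many base points of $\theta$, including infinitely near ones.
\end{proposition}

\begin{proof}
Let $F=f^n$. Let $B_n$ be the branch divisor of $F$ on $X$, that is, the pushforward of the ramification divisor of a resolution of $F$. Let $H_n$ be a general member of $|H|$, and put $\Delta_n=2B_n+F_*H_n$. Since $C$ is ordinary, it is not a component of $\Delta_n$.

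All but finitely many points $q$ of $C$ are smooth points of its strict transform of one of the following two kinds, and we consider only these. Either $q\in X$; then we put $Y=X$ and $q'=q$, and let $\Gamma$ be a general member of $|H|$ through $q$. Or $q$ lies on exactly one exceptional curve $\Gamma$ of the smallest model $Y$ containing it, and $\Gamma$ is transverse to $C$; then we let $q'$ be the point whose blow-up is $\Gamma$. In both cases
\[
\theta_Y\cdot\Gamma\leq\theta\cdot H,\qquad(\Delta_n\cdot\Gamma)_q\leq m_{q'}(\Delta_n),
\]
where $\Delta_n$ also denotes its strict transform.

Let $F\colon\widetilde Y\to Y$ be the normalization of $Y$ in the function field of the source. It is a finite map of degree $e^n$. Call $y\in F^{-1}(q)$ \emph{tame} if, near $y$, the map $F$ is unramified away from $F^{-1}(\Gamma)$ and the birational map $\widetilde Y\rat X$ is regular. Let $r_y$ be the local degree of $F$ at $y$.

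\medskip\noindent\emph{Step 1: the points $y$ which are not tame satisfy $\sum r_y\leq m_{q'}(\Delta_n)$.}
We work in complex analytic coordinates at $q$ in which $\Gamma$ is the first coordinate's zero locus. Suppose that a ramification curve not lying over $\Gamma$ passes through $y$. Consider the preimage near $y$ of a general disc parallel and close to $\Gamma$. The germ $(\widetilde Y,y)$ is irreducible, so monodromy around $\Gamma$ permutes the components of this preimage transitively. If there are $\nu$ of them, each has degree $r_y/\nu$ over the disc, and this degree is at least $2$ because one of them is ramified. By Riemann--Hurwitz their total ramification is at least $r_y-\nu\geq r_y/2$. So points $y$ of this type contribute at most $2(B_n\cdot\Gamma)_q$.

At any other $y$, the cover is branched at most along $\Gamma$. So $y$ is smooth and $F$ has the form
\begin{equation}\label{eq:local}
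(u,v)\mapsto(u^{r},v),\qquad r=r_y.
\end{equation}
If $\widetilde Y\rat X$ is not regular at $y$, the strict transform of $H_n$ passes through $y$ and meets $F^*\Gamma$ there with multiplicity at least $r$. So these points contribute at most $(F_*H_n\cdot\Gamma)_q$.

\medskip\noindent\emph{Step 2: multiplicities at tame points.}
A tame point $y$ is a point on or infinitely near $X$. Let $y=y_1,\dots,y_r$ be the base points of the ideal $(u^r,v)$ in \eqref{eq:local}. They are the first $r$ points on the branch $v=0$. The part of $F^*E_q$ lying over $y$ is $\sum E_{y_i}$, and its pushforward is $rE_q$. Moreover, over $y$ we have $E_y\leq\operatorname{div}(u)=\frac1rF^*\Gamma$, so $F_*E_y\leq\Gamma$ as divisors on any high model. Intersecting with $\theta$ and using $F^*\theta=\kappa^n\theta$, we obtain
\begin{equation}\label{eq:tame}
\sum_{i=1}^ra_{y_i}=r\kappa^{-n}a_q,\qquad a_{y_i}\leq a_y\leq\kappa^{-n}\,\theta\cdot H.
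\end{equation}
Different tame points give disjoint sets of points $y_i$.

\medskip\noindent\emph{Step 3: the case $\kappa>1$.}
We first show that $\beta_n=H\cdot B_n$ is $O(e^n)$. The number $\beta_n$ is the total ramification of the normalized preimage under $f^n$ of a general member of $|H|$. The $(n+1)$-st preimage is a cover of degree $e$ of the $n$-th, and it is branched only at places centered on $Z$. Hence
\[
\beta_{n+1}\leq e\beta_n+e\,(Z\cdot f^{n*}H).
\]
This proves the bound if $e>\lambda$. If $e=\lambda$, then $\theta=\theta^*$. In that case put $k_p=f^{n*}H\cdot E_p$, a nonnegative integer. The ramification formula gives
\[
\beta_n=K_X\cdot f^{n*}H+\sum k_p-e^nK_X\cdot H.
\]
By Proposition \ref{prop:BFJ}(4), $k_p=c\lambda^na_p+w_p$, where $c=H\cdot\theta_*$ and $\sum w_p^2=O(e^n)$. If $k_p>2c\lambda^na_p$, then $k_p\leq k_p^2\leq4w_p^2$. So $\sum k_p\leq2c\lambda^n\sum a_p+4\sum w_p^2=O(e^n)$, and the bound follows again.

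In both cases we also have $H\cdot f^n_*H=O(e^n)$. So there is an integer $M\geq1$ with $\sum_{p\in C}m_p(\Delta_n)\leq C\cdot\Delta_n\leq Me^n$ for all $n$. Suppose that $C$ passes through infinitely many base points. Fix $2M$ of them with distinct $q'$, and let $a>0$ be the least of their multiplicities $a_q$. For each $n$, one of them has $m_{q'}(\Delta_n)\leq e^n/2$. By Step 1, the tame points above it have total local degree at least $e^n/2$. Then \eqref{eq:tame} gives
\[
\sum_{a_p\leq\kappa^{-n}\theta\cdot H}a_p\ \geq\ \frac a2\Bigl(\frac e\kappa\Bigr)^n\ \geq\ \frac a2.
\]
The left side tends to zero because $\theta$ is summable, a contradiction.

\medskip\noindent\emph{Step 4: the case $\kappa=1$.}
Let $F=f^n$ fix $C$, and let $\varphi$ be the induced map on the places of $C$. It has degree at least $2$. For a place $c$ with successive centers $p_1(c),p_2(c),\dots$, put $t_k(c)=\sum_{j\geq k}a_{p_j(c)}$. Then $\sum_ct_1(c)\leq\theta_X\cdot C$, so each positive level set of $t_1$ is finite.

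For $c$ outside a finite set $J$, the map $\varphi$ is unramified at $c$ and $F$ is a local isomorphism at $p_1(c)$, so that $t_1(\varphi(c))=t_1(c)$. A positive level set disjoint from $\varphi(J)$ would contain its own preimage, which has more elements unless both are empty. Hence only finitely many places carry base points.

It remains to exclude places with infinitely many. Let $\varphi(c')=c$ with ramification index $r$. For large $k$, the divisor $\Delta_n$ misses $p_{k-1}(c)$, so every point above $q=p_k(c)$ is tame. Choose the coordinate $v$ in \eqref{eq:local} to be an equation of $C$. Then the points $y_i$ attached to the center of $c'$ are $r$ consecutive centers of $c'$, and replacing $k$ by $k+1$ gives the next $r$ centers. So for some constant $k_0$ and all large $k$, equation \eqref{eq:tame} gives
\[
t_{rk+k_0}(c')=r\,t_k(c).
\]
The finite set of places with infinitely many base points therefore contains its own preimage. If it is nonempty, then after replacing $n$ by a multiple we may take $c'=c$ in this set, with $r\geq2$. This is impossible, because $t_k(c)$ is positive and non-increasing in $k$.
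\end{proof}

\begin{proposition}\label{prop:energy}
Let $\theta$ be a nonzero nef class with $\theta^2=0$ and $f^*\theta=\kappa\theta$. Consider the ordinary periodic curves $C$ such that $d(C)>1$ and $\theta_Y\cdot C=0$ on some model $Y$. All but finitely many of them satisfy $d(C)=e/\kappa$.
\end{proposition}

\begin{proof}
Here we work with $\RR$-divisors on models, identified with their pullbacks, rather than with their classes. The operators $f^*$ and $f_*$ act on these divisors and preserve effectivity, and
\[
\ord_E(f_*D)=\sum_{f(E')=E}\deg(f|_{E'})\ord_{E'}(D).
\]
Let $\cD$ be the span of the effective divisors $D$ with $\theta\cdot D=0$. Equivalently, an element of $\cD$ is supported, on some model $Y$, on components $\Gamma$ with $\theta_Y\cdot\Gamma=0$. Since $f_*\theta=(e/\kappa)\theta$, the space $\cD$ is preserved by $f^*$ and $f_*$. By the Hodge index theorem, $(D,D')=-D\cdot D'$ is positive semidefinite on $\cD$. Put $Q(D)=(D,D)$. Then $Q(f^*D)=eQ(D)$ and $Q(f_*D)\leq eQ(D)$.

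Call two prime divisors \emph{linked} if they are components of an effective divisor in $\cD$ whose support on some model is connected. Linkage is transitive. It is preserved by $f$, since the image of a connected set is connected.

Let $C$ be a curve as in the statement, with period $N$, and put $g=f^N$ and $d=d(C)^N\geq2$. Let $\cD_C\subset\cD$ consist of those $D$ which have order zero along every ordinary curve other than $C$. All preimages of ordinary curves are ordinary and unramified. So $g_*$ preserves $\cD_C$, and
\[
\ord_C(g_*D)=d\ord_C(D)\quad(D\in\cD_C),\qquad\ord_C(g^*D)=\ord_C(D)\quad(D\in\cD).
\]
Let $m$ be the infimum of $Q$ on the nonempty set $\{D\in\cD_C:\ord_C(D)=1\}$, and let $D_k$ be a minimizing sequence. Replacing the coefficients of $D_k$ by their absolute values does not increase $Q$, and neither does discarding the connected components of its support that miss $C$. So we may assume that $D_k$ is effective with connected support.

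We claim that $m=0$. If $D\in\cD_C$ has $\ord_C(D)=0$, then $Q(D_k+tD)\geq m$ for all real $t$, so
\[
(D_k,D)^2\leq(Q(D_k)-m)\,Q(D).
\]
Taking $D=g_*D_k-dD_k$ gives $(g^*D_k,D_k)=(D_k,g_*D_k)\to dm$. In the same way, $(D_k,D')\to m$ for every fixed $D'\in\cD_C$ with $\ord_C(D')=1$. Fix $l$, and on a model carrying $g^*D_l$ write $g^*D_l=D'+D''$. Here $D'\in\cD_C$ has $\ord_C(D')=1$, and $D''$ is an effective combination of strict transforms of ordinary curves other than $C$. Then $(D_k,D'')\leq0$, so $\limsup_k(D_k,g^*D_l)\leq m$. By the parallelogram law, $(D_k)$ is a Cauchy sequence for $Q$. Letting $l\to\infty$ gives $dm\leq m$, which proves the claim.

Next we show that no other ordinary curve is linked to $C$. Otherwise there is a chain $C=\Gamma_0,\Gamma_1,\dots,\Gamma_s$ of distinct prime divisors on one model $Y$, with $\theta_Y\cdot\Gamma_i=0$ and $\Gamma_{i-1}\cdot\Gamma_i>0$, such that $\ord_{\Gamma_s}(D_k)=0$ for all $k$. Since $Q(D_k)\to0$, we have $D_k\cdot\Gamma_i\to0$. On the other hand,
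\[
D_k\cdot\Gamma_i\geq\ord_{\Gamma_i}(D_k)\,\Gamma_i^2+\ord_{\Gamma_{i-1}}(D_k).
\]
Descending induction on $i$ gives $\ord_C(D_k)\to0$, which is false.

Suppose that two curves $C,C'$ as in the statement are linked to $f^i(Z_0)$ and $f^j(Z_0)$ respectively, with $i\leq j$. Then $f^{j-i}(C)$ is linked to $C'$, and hence equals $C'$. As $Z$ has finitely many components, we may discard finitely many cycles and assume that $C$ is linked to no other curve at all. The images of $D_k$ and $g_*D_k$ on $X$ are then exactly $C$ and $dC$.

Put $c=(H\cdot C)/(H\cdot\theta)$. The class $D_k-c\theta$ is orthogonal to $H$ and has square $D_k^2\to0$, so $D_k\to c\theta$ in $L^2$. Therefore
\[
d\,(H\cdot C)=\lim_kH\cdot g_*D_k=c\,(H\cdot g_*\theta)=(e/\kappa)^N(H\cdot C).\qedhere
\]
\end{proof}

We say that a sequence of cycles \emph{converges} to $\gamma$ if every neighborhood of $\gamma$ contains all the curves of all but finitely many of the cycles. Our last proposition treats the case in which the limit is not an eigenclass of $f^*$.

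\begin{proposition}\label{prop:galois}
Assume $e<\lambda^2$ and $\theta_*^2>0$. In a sequence of distinct cycles of ordinary curves converging to $[\theta_*]$, all but finitely many cycles have $d(C)=\lambda$.
\end{proposition}

\begin{proof}
Since $d(C)\to\lambda$ along the sequence, it suffices to show that $d(C)$ takes finitely many values. Rescale so that $\theta_*^2=\theta^*\cdot\theta_*=1$, and put $\rho=e/\lambda^2<1$.

\medskip\noindent\emph{Step 1: a Galois action.}
Let $\KK=\QQb(X)$, and extend $f^*\colon\KK\to\KK$ to an automorphism $\sigma$ of an algebraic closure $\KKb$. For $n\in\ZZ$, put $\KK_n=\sigma^{-n}\KK$ and $G_n=\Gal(\KKb/\KK_n)$. The fields increase with $n$ and $[G_n:G_{n+1}]=e$. Let $G=\bigcup G_n$.

Let $V$ be the direct limit, under pullback, of the spaces $L^2(\mathbb L)$ attached to the finite extensions $\mathbb L\subset\KKb$ of $\KK$. We divide the intersection form on $L^2(\mathbb L)$ by $[\mathbb L:\KK]$, so that it descends to $V$. The automorphism $\sigma$ acts on $V$, extends $f^*$, and multiplies the form by $e$. The group $G$ preserves the form. It also fixes $\theta^*$, because $\theta^*=\lambda^{-n}\sigma^n\theta^*$ is defined over $\KK_{-n}$.

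On the affine space $\{\alpha\in V:\alpha\cdot\theta^*=1\}$, the formula $\|\alpha-\beta\|^2=-(\alpha-\beta)^2$ defines a pseudometric. Its separated completion is an affine Hilbert space. On this space $G$ acts by isometries, each $G_n$ acts continuously, and $s=\mu\sigma^{-1}$ is a similarity of ratio $\rho^{1/2}$. Put $\theta_n=s^n\theta_*\in L^2(\KK_n)$, so that $\theta_n^2=\rho^n$. The relation $f_*\theta_*=\lambda\theta_*$ says that for $n\geq m$ the class $\theta_m$ is the orthogonal projection of $\theta_n$ to $L^2(\KK_m)$, that is, its $G_m$-average. Hence $\|\theta_m-\theta_n\|^2=\rho^m-\rho^n$. So $\theta_n$ converges as $n\to\infty$ to the fixed point $\eta$ of $s$, and $\|\theta_0-\eta\|=1$. Distinct elements of $G\theta_0$ are at positive distance, since they have the same square and cannot differ by a nonzero multiple of $\theta^*$.

We claim that bounded subsets of $G\theta_0$ are finite. The sets $\Lambda_n=G_n\eta=s^n\Lambda_0$ are compact. The set $\Lambda_{-1}\setminus\Lambda_0$ is a finite union of $G_0$-orbits, so its distance from $\eta$ is at least some $\varepsilon>0$. Applying powers of $s$ shows that $G\eta\setminus\Lambda_{-k}$ has distance at least $\varepsilon\rho^{-k/2}$ from $\eta$, for all $k\geq0$. Two facts follow. Every bounded subset of $G\eta$ lies in some $\Lambda_{-k}$. And for every $\tau\in G$, the set $\tau\Lambda_0$ is at distance at least $\varepsilon$ from its complement in $G\eta$. The compact set $\Lambda_{-k}$ has only finitely many subsets with this separation property. Finally, $\tau\Lambda_0$ lies on the unit sphere about $\tau\theta_0$, and it determines $\tau\theta_0$ as the only point of its closed convex hull equidistant from all its points. This proves the claim. In particular, the set
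\[
\Sigma=\{\alpha\in G\theta_0:\|\alpha-\eta\|\leq3\rho^{-1/2}\}
\]
is finite.

Let $S\subset G$ be the stabilizer of $\eta$. It is normalized by $\sigma$. Put $S_n=S\cap G_n$ and $b=[S_{-1}:S_0]$, so that $[S_{-n}:S_0]=b^n$ for $n\geq0$. We will show that $d(C)\in\{b,\lambda,\mu\}$ for all but finitely many of our cycles.

\medskip\noindent\emph{Step 2: the curves approximate $\eta$.}
Let $(C_j)_{j\in\ZZ}$ be one of the cycles, with $f(C_j)=C_{j+1}$ and $C=C_0$. The valuations $\ord_{C_{-n}}\circ\,\sigma^n$ on the fields $\KK_n$ are compatible. Extend them to a valuation $w$ of $\KKb$, and say that $w$ is \emph{adapted} to the cycle. Each $w\circ\sigma^{-n}$ is then also adapted to it. For $\tau\in G$, the restriction of $w\circ\tau$ to $\KK$ is a prime divisor $C^\tau$. If $\tau\in G_{-n}$ with $n\geq0$, then $f^n(C^\tau)=C_n$, so $C^\tau$ is an ordinary curve.

For a nef or Cartier class $\alpha$ over $\mathbb L$, define $\Phi_w(\alpha)$ to be $\langle\alpha,w|_{\mathbb L}\rangle$ divided by the residue degree of $w|_{\mathbb L}$ over $w|_\KK$. By \eqref{eq:proj}, this does not depend on $\mathbb L$. If $\tau$ is in $G$ or is a power of $\sigma$, then $\Phi_{w\circ\tau}$ is a positive multiple of $\Phi_w\circ\tau$.

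Let $w_i$ be adapted to the $i$-th cycle. By \eqref{eq:cont} and Lemma \ref{lem:lower}, $\Phi_{w_i}(\theta_0)>0$ for large $i$. We claim that
\begin{equation}\label{eq:poisson}
\frac{\Phi_{w_i}(\alpha)}{\Phi_{w_i}(\theta_0)}\longrightarrow\frac{1+\|\alpha-\eta\|^2}2\qquad(\alpha\in G\theta_0).
\end{equation}
There are countably many fields $\mathbb L$. After passing to a subsequence, the forms $\Phi_{w_i}/\Phi_{w_i}(\theta_0)$ therefore converge on the Cartier classes of each $\mathbb L$ to a nef class $\gamma_{\mathbb L}$, and these classes are compatible under projection. Since the cycles converge to $[\theta_*]$, the class $\gamma_{\KK_n}$ is proportional to $\theta_n$. It projects to $\gamma_\KK=\theta_0$, so it equals $\theta_n$. For $\mathbb L\supset\KK_n$ it follows that
\[
\gamma_{\mathbb L}\cdot\theta^*=1,\qquad0\leq\|\gamma_{\mathbb L}-\theta_n\|^2=\rho^n-\gamma_{\mathbb L}^2\leq\rho^n.
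\]
A class $\alpha=\tau\theta_0$ is a copy of the summable class $\theta_*$ over the field $\tau\KK$. Applying \eqref{eq:cont} to the curves $C^\tau$ shows that the left side of \eqref{eq:poisson} converges to
\[
\gamma_{\mathbb L}\cdot\alpha=\tfrac12\bigl(\gamma_{\mathbb L}^2+1+\|\gamma_{\mathbb L}-\alpha\|^2\bigr)
\]
for every $\mathbb L$ containing $\KK_n$ and $\tau\KK$. Letting $n\to\infty$ proves \eqref{eq:poisson}.

Discard finitely many cycles. We may then assume that for every adapted $w$, every $\alpha\in\Sigma$ and every $n\in\ZZ$, we have $\Phi_w(\theta_n)>0$ and
\begin{equation}\label{eq:approx}
\left|\frac{\Phi_w(s^n\alpha)}{\Phi_w(\theta_n)}-\frac{1+\|\alpha-\eta\|^2}2\right|\leq\frac12.
\end{equation}
Indeed, the case $n=0$ follows from \eqref{eq:poisson}, and the general case is the case $n=0$ for $w\circ\sigma^{-n}$.

\medskip\noindent\emph{Step 3: if $\tau\in G$ fixes $w$, then $\tau\in S$.}
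Say $\tau\in G_{-k}$. Since $\tau$ fixes both $w$ and $\theta_{-k}$, we have $\Phi_w\circ\tau=\Phi_w$. Put $\alpha_n=s^{-n}\tau\theta_n\in G\theta_0$. We show by induction that $\|\alpha_n-\eta\|\leq2$ for $n\geq-k$, starting from $\alpha_{-k}=\theta_0$. If the bound holds for $n$, then
\[
\|\alpha_{n+1}-\eta\|\leq\rho^{-1/2}\bigl(\|\alpha_n-\eta\|+\|\theta_1-\theta_0\|\bigr)\leq3\rho^{-1/2},
\]
so $\alpha_{n+1}\in\Sigma$. Now $\Phi_w(s^{n+1}\alpha_{n+1})=\Phi_w(\theta_{n+1})$, and \eqref{eq:approx} gives $\|\alpha_{n+1}-\eta\|\leq2$. Thus $\|\tau\theta_n-\eta\|\leq2\rho^{n/2}$ for all $n\geq-k$, and so $\tau\eta=\eta$.

\medskip\noindent\emph{Step 4: computing $d(C)$.}
Consider the set of curves $\mathcal C=\{C^\tau:\tau\in S\}$.

Suppose first that $\mathcal C$ is finite. Each curve $C'$ with $f^n(C')=C_n$ equals $C^\tau$ for exactly $\deg(f^n|_{C'})$ cosets $\tau G_0$ in $G_{-n}$. The cosets giving $C$ itself are represented by elements fixing $w$, which lie in $S_{-n}$ by Step 3. Exactly $b^n$ cosets meet $S_{-n}$. Hence
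\[
\deg(f^n|_C)\leq b^n\leq\sum_{C'\in\mathcal C}\deg(f^n|_{C'}).
\]
The orbit of each $C'$ merges with that of $C$, so the right side is $O(\deg(f^n|_C))$. Therefore $d(C)=b$.

Now suppose that $\mathcal C$ is infinite. For $\tau\in S$ and $k\geq0$, we have $\theta_{-k}=\mu^{-k}f^{k*}\theta_*$, and so
\[
\frac{\langle f^{k*}\theta_*,C^\tau\rangle}{\langle\theta_*,C^\tau\rangle}=\mu^k\,\frac{\Phi_w(\tau\theta_{-k})}{\Phi_w(\tau\theta_0)}.
\]
The class $\tau\theta_{-k}$ lies in $s^{-k}S\theta_0$, and all elements of $S\theta_0$ are at distance $1$ from $\eta$. By \eqref{eq:approx}, the displayed ratio is within a factor $3$ of its value for $\tau=1$. By \eqref{eq:proj}, that value is comparable to $d(C)^k$, uniformly in $k$. Let $\gamma\in\cN$ be a limit of distinct curves in $\mathcal C$. Then $\gamma\cdot\theta_*>0$, since $\theta_*^2>0$. For fixed $k$, all but finitely many of these curves have a curve as $k$-th image, and these images converge to $T^k\gamma$. Applying \eqref{eq:proj} and \eqref{eq:cont}, we find that $f^k_*\gamma\cdot\theta_*$ is comparable to $d(C)^k$. But by Proposition \ref{prop:BFJ}, this number grows like $\lambda^k$ if $\gamma\neq[\theta^*]$, and like $\mu^k$ if $\gamma=[\theta^*]$. So $d(C)\in\{\lambda,\mu\}$.
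\end{proof}

It remains to put the three propositions together.

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Suppose there is an infinite sequence of distinct cycles with $d(C)\notin\{1,\lambda,\mu\}$. We may assume that their curves are ordinary. They have geometric genus at most one, since they admit self-maps of degree greater than one. By \eqref{eq:proj}, they are $\theta$-null for every nef class $\theta$ with $f^*\theta=\lambda\theta$ or $f^*\theta=\mu\theta$.

It is enough to show that $e\geq\lambda$ and that there is a pair $(\theta,\kappa)$ as in Proposition \ref{prop:finite} with $\theta^2=0$. For then each of our curves is $\theta$-null and passes through finitely many base points, so by \eqref{eq:tail} it satisfies $\theta_Y\cdot C=0$ on some model. Proposition \ref{prop:energy} then gives $d(C)=e/\kappa\in\{\lambda,\mu\}$ for all but finitely many of them, a contradiction.

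If $e=\lambda^2$, take $\theta=\theta_*$ and use Lemma \ref{lem:lower}. By \eqref{eq:cont}, any limit $\gamma\in\cN$ of our curves has $\gamma\cdot\theta=0$. So $\theta^2=0$, as required.

Let $e<\lambda^2$. We show that a subsequence of the cycles converges to $[\theta^*]$ or to $[\theta_*]$. The limit points of their curves form a compact set $\Omega\subset\cN$ with $T(\Omega)=\Omega$. If $[\theta^*]\notin\Omega$, then $\Omega=\{[\theta_*]\}$ by \eqref{eq:NS}. Otherwise, pass to a subsequence in which one curve of each cycle tends to $[\theta^*]$. Let $U$ be a closed neighborhood of $[\theta^*]$ not containing $[\theta_*]$, and suppose that infinitely many of these cycles leave $U$. In each of them, take the last curve outside $U$ before the chosen one. A limit of these curves is a point $\gamma\in\cN\setminus\{[\theta^*]\}$ with $T^k\gamma\in U$ for all $k\geq1$, contrary to \eqref{eq:NS}. So these cycles converge to $[\theta^*]$.

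Along our convergent subsequence, $d(C)$ tends to $\mu$ or to $\lambda$. As $1\leq d(C)\leq e$, either limit forces $e\geq\lambda$. If the cycles converge to $[\theta^*]$, then $\theta^*$ is summable by Lemma \ref{lem:bog}, and we take $(\theta,\kappa)=(\theta^*,\lambda)$. If they converge to $[\theta_*]$, then $\theta_*^2=0$ by Proposition \ref{prop:galois}, and Lemma \ref{lem:lower} allows us to take $(\theta,\kappa)=(\theta_*,\mu)$.
\end{proof}

\begin{remark}
Two related questions are not settled here. First, \cite[Conjecture 6d]{KS1} predicts that a dense orbit has arithmetic degree $\lambda_1(f)$. When $\lambda_1(f)\leq\lambda_2(f)<\lambda_1(f)^2$, Proposition \ref{prop:dense} does not exclude the value $\lambda_2(f)/\lambda_1(f)$. Second, Lesieutre and Satriano also proposed restricting Conjecture \ref{conj:KS} to maps which preserve no fibration on any invariant subvariety. The map of Theorem \ref{thm:three} preserves a pencil of planes, so it does not bear on that version. By Theorem \ref{thm:two}, a counterexample to it would have dimension at least three.
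\end{remark}

\end{document}
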